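# Homological stability for diffeomorphisms of $W_{g,1}$, one handle at a time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of all five parts of Sierra's stability theorem for $B\mathrm{Diff}_\partial(W_{g,1}^{2n})$, for $n\ge3$ odd. The proof uses one resolution by embedded discs and one connectivity statement about partial bases. It needs no $E_k$-algebras, no block diffeomorphisms and none of Borel's theorems. It also gives a stronger result: stability of slope $1$ once $2$ is inverted.

## 1. Introduction

Fix an odd $n\ge 3$. For a compact $2n$-manifold $V$ write $\mathcal M(V)=B\mathrm{Diff}_\partial(V)$. Let $W_{g,1}=D^{2n}\#(S^n\times S^n)^{\#g}$ and $M_g=\mathcal M(W_{g,1})$. We regard maps as pairs, and for $g\geq 1$ write $R_g=(M_g,M_{g-1})$ for the stabilisation map $s$. A map is **$d$-acyclic** if its relative homology vanishes in degrees $\le d$. It is then surjective on $H_d$ and bijective on lower homology.

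### Previous results

The best ranges I know of are those of Sierra [Si, Theorem A], who proved that $R_g$ is $d$-acyclic in the following cases.

| | dimension | coefficients | range |
|---|---|---|---|
| (i) | $n=3,7$ | $\mathbb Z$ | $3d\le 2g-1$ |
| (ii) | $n\ne3,7$ | $\mathbb Z$ | $2d\le g-2$ |
| (iii) | $n\ne3,7$ | $\mathbb Z[\frac12]$ | $3d\le 2g-4$ |
| (iv) | $n=3,7$ | $\mathbb Q$ | $d<\frac{3n-6}{3n-5}g$ |
| (v) | $n\ne3,7$ | $\mathbb Q$ | $d<\frac{3n-6}{3n-5}(g-1)$ |

Part (ii) is originally due to Galatius and Randal-Williams [GRW]. Sierra's proof is the only one I know of the whole statement. It constructs an $E_{2n-1}$-algebra of manifolds, bounds its cells using splitting complexes and arc complexes, and applies the stability theorems of [GKRW, Si2]. Its rational parts also use work of Berglund–Madsen, Borel and Krannich [Kr1], and a comparison of diffeomorphisms with block diffeomorphisms.

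Direct proofs of slope $2/3$ are known for surfaces [HVW] and for symplectic groups [SW]. Slope $1$ over $\mathbb Z[\frac12]$ is known for many general linear groups, by $E_k$-methods [KMP, BMS].

### What is new

Put $\varepsilon=0$ if $n=3,7$, and $\varepsilon=1$ otherwise.

**Theorem 1.** *The map $R_g$ is $d$-acyclic*

* *(a) over $\mathbb Z[\frac12]$, if $d\le g-1-\varepsilon$;*
* *(b) over $\mathbb Z$, if $2d\le g-2$;*
* *(c) over $\mathbb Z$, if $n=3,7$ and $3d\le 2g-1$.*

Parts (b) and (c) are (ii) and (i). Part (a) implies (iii), (iv) and (v), and improves the slope of each.

As Harer [Ha] does for surfaces, we attach one handle at a time. We resolve by systems of disjoint $n$-discs with parallel boundaries. These boundaries move in an $n$-dimensional family, so the discs can be permuted. Once $2$ is inverted, the sign representation kills the relevant contribution of every system with at least two discs, which gives (a). Quillen's spectral sequence for the same resolution gives (b). It also gives (c), after a Künneth argument in one borderline degree.

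Beyond textbook topology, including the Whitney trick, we quote three results. They are Wall's classification of handlebodies, a general lemma on semi-simplicial spaces, and, for (c) only, Kreck's exact sequences in genus $\le2$. They are stated below as (W), (D) and (K). No stability theorem is quoted, and the connectivity of every complex is proved here.

Complexes of discs appear in [Si]. Lifting from algebra by the Whitney trick, and discretisation, follow [GRW]. Filtering partial bases by a coordinate goes back to Maazen [Ma], and complete joins come from [HW]. The idea that surjectivity on $H_1$ in genus $2$ should yield slope $2/3$ is from [GKRW].

## 2. Two simplicial tools

Write $|\sigma|$ for the number of vertices of a simplex $\sigma$. "$(-1)$-connected" means nonempty, and lower connectivity is no condition. A complex is **$c$-good** if $\mathrm{Lk}(\sigma)$ is $(c-|\sigma|)$-connected for every simplex $\sigma$, including $\sigma=\emptyset$.

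**Coning.** Suppose $X$ is obtained from $Y$ by attaching $\sigma*\Lambda$ along $\partial\sigma*\Lambda$, where $\sigma\neq\emptyset$ and $\Lambda$ is $(c-|\sigma|)$-connected. Then $(X,Y)$ is $c$-connected, because we attach a contractible complex along a $(c-1)$-connected one.

**Lemma 2.** *Let $\pi:E\to A$ be a simplicial map, with $A$ countable and $c$-good. Suppose the vertices of $E$ carry a symmetric relation, "compatible", such that:*

1. *the simplices of $E$ are the pairwise compatible sets that map bijectively onto simplices of $A$;*
2. *for each vertex $a$ of $A$ and each finite set of vertices over $\mathrm{Lk}(a)$, some vertex over $a$ is compatible with all of them.*

*Then $E$ is $c$-good.*

*Proof.* The hypotheses pass to links, so it suffices to show that $E$ is $c$-connected. Let $F$ be a finite set of vertices of $E$. Choose lifts $\tilde a$ of the vertices $a$ of $A$ one at a time. Make $\tilde a$ compatible with all those earlier lifts and members of $F$ that lie over $\mathrm{Lk}(a)$. The lifts span a copy $\tilde A$ of $A$.

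The full subcomplex on $F\cup\tilde A$ is built from $\tilde A$ by attaching $\tau*\mathrm{Lk}_A(\pi\tau)$ for the simplices $\tau\subset F\setminus\tilde A$, in order of dimension. By coning, it is $c$-connected. Every sphere in $E$ lies in such a subcomplex. ∎

If $\pi$ is surjective on vertices and (1) holds with all pairs compatible, we call $E$ a **complete join** over $A$. The lemma applies to these.

## 3. Partial bases

We consider three kinds of lattice $L$, each with an alternating form $\lambda$ and a function $q:L\to\mathbb Z/2$.

* *Linear:* rank $m$, with $\lambda=0$ and $q=0$. Put $c(L)=m-2$.
* *Symplectic:* rank $2m$, with $\lambda$ unimodular and $q=0$. Put $c(L)=m-2$.
* *Quadratic:* rank $2m$, with $\lambda$ unimodular and $q(x+y)=q(x)+q(y)+\lambda(x,y)$, of either Arf invariant. Put $c(L)=m-3$.

The vertices of the complex $I(L)$ are the primitive vectors with $q=0$, up to sign. Its simplices are the pairwise orthogonal sets that are part of a basis. For a simplex $\sigma$, the lattice $L_\sigma=\sigma^\perp/\langle\sigma\rangle$ has the same kind as $L$, and $c(L_\sigma)=c(L)-|\sigma|$.

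Given a surjection $\phi:L\to\mathbb Z$, the *level* of $\pm a$ is $|\phi(a)|$. Let $I_K(L,\phi)$ be the full subcomplex on the vertices with level in $K$. Put $J(L,\phi)=I_{\{1\}}(L,\phi)$, and represent its vertices by vectors with $\phi=1$.

Call $K$ **admissible** if either $K=\mathbb Z_{\ge0}$, or $1\in K\subset\mathbb Z_{>0}$ and $\mathbb Z_{>0}\setminus K$ is closed under addition. Examples are $\{1,\dots,h\}$ for $h\geq1$, and $\mathbb Z_{>0}\setminus h\mathbb Z$ for $h=0$ or $h\ge2$. Admissibility implies:

$$\text{if } k\in K \text{ and } 0<r<k,\text{ then } r\in K \text{ or } k-r\in K.\tag{1}$$

**Proposition 3.** *If $K$ is admissible, then $I_K(L,\phi)$ is $c(L)$-good. In particular, $I(L)$ and $J(L,\phi)$ are $c(L)$-good.*

For $I(L)$ in the linear and symplectic cases, compare [Ma] and [KL].

*Proof.* We treat the three kinds in the order listed, each by induction on $m$. Write $c=c(L)$ and $J=J(L,\phi)$. We use two remarks about a primitive vector $w$ in a symplectic or quadratic lattice $L$.

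*Supports.* By unimodularity, $\lambda(w,\sigma^\perp)\subset k\mathbb Z$ if and only if $w\in\langle\sigma\rangle+kL$. If this holds and $k=0$ or $k\ge2$, then $\sigma$ has a unique smallest face with the same property. It consists of the vertices whose coefficient in $w$ is nonzero mod $k$, and it is nonempty. We call it the support of $w$ mod $k$.

*Quotients.* Regard $w^\perp/w$ as having the same kind as $L$ if $q(w)=0$, and as symplectic if $q(w)=1$. Then
$$c(w^\perp/w)=c(L)-1\ \text{ if } q(w)=0,\qquad c(w^\perp/w)=c(L)\ \text{ if } q(w)=1.\tag{2}$$
The simplices $\tau$ of $I(L)$ for which $\tau\sqcup\{w\}$ is an orthogonal partial basis form a complete join over $I(w^\perp/w)$. (When $q(w)=1$, adding $w$ to a lift corrects its value of $q$.)

**Step 0: links.** Let $\sigma\ne\emptyset$. We can alter a vector of $\sigma^\perp$ by multiples of a vertex of $\sigma$. By (1), every vertex of $I(L_\sigma)$ therefore has a lift with level in $K$. So $\mathrm{Lk}(\sigma)$ is a complete join over $I(L_\sigma)$, and is $(c-|\sigma|)$-connected. It remains to show that $I_K$ is $c$-connected.

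**Step 1: the pair $(I_K,J)$ is $c$-connected.** Add the levels $k\in K\setminus\{1\}$ in increasing order, except that $0$, if present, comes last. For a simplex $\sigma$ whose vertices all have level $k$, the map $\phi$ induces $\bar\phi:L_\sigma\to\mathbb Z/k$.

First add the $\sigma$ with $\bar\phi\ne0$, in order of dimension, each joined with its link in the earlier levels. By (1), this link is a complete join over the full subcomplex of $I(L_\sigma)$ on the vertices with $\bar\phi\ne0$. By elementary divisors, $\ker\bar\phi=\phi'^{-1}(h\mathbb Z)$ for a surjection $\phi':L_\sigma\to\mathbb Z$ and some $h\ne1$. That subcomplex is thus $I_{\mathbb Z_{>0}\setminus h\mathbb Z}(L_\sigma,\phi')$, which is $(c-|\sigma|)$-good. So coning applies. In the linear case there are no other $\sigma$.

Otherwise write $\phi=\lambda(e,-)$. Each remaining $\sigma$ contains a unique support $\sigma_0$ of $e$ mod $k$. Every vertex adjacent to $\sigma_0$ has level divisible by $k$, and hence equal to $k$ at this stage. We finish level $k$ by attaching each $\sigma_0*\Lambda$ along $\partial\sigma_0*\Lambda$, where $\Lambda$ is the link of $\sigma_0$ in level $k$. This $\Lambda$ is a complete join over $I(L_{\sigma_0})$, so coning applies again.

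It remains to show that $J$ is $c$-connected. Suppose $c=-1$, and take $f$ with $\phi(f)=1$. It is a vertex unless $L$ is quadratic. In that case $m=2$, the plane $\langle e,f\rangle^\perp$ contains a $z$ with $q(z)=1$, and $f$ or $f+z$ is a vertex. From now on assume $c\ge0$, so that $m\ge2$.

**Step 2: hyperplane sections of $J$.** Call a subcomplex of $J$ *negligible* if its $c$-skeleton is null-homotopic in $J$. If $Y$ is negligible and $(X,Y)$ is $c$-connected, then $X$ is negligible.

Let $\psi$ be any functional such that $(\phi,\psi):L\to\mathbb Z^2$ is onto. In the non-linear cases write $\psi=\lambda(u,-)$, and require also $\lambda(e,u)=0$. Such a $\psi$ exists. Let $B$ be the full subcomplex of $J$ on $\ker\psi$. For $\sigma\in B$ define $k(\sigma)\ge0$ by $\psi(\sigma^\perp)=k(\sigma)\mathbb Z$. The simplices with $1\le k(\sigma)\le h$ form a subcomplex $B_h$.

*Claim: $B_h$ is $(c-1)$-connected for all $h\ge1$, and $B$ is negligible.*

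In the linear case $B_h=B=J(\ker\psi,\phi)$. This is $(c-1)$-connected, and it lies in the link of any vertex with $\psi=1$.

In the other cases, $k(\sigma)$ is the divisibility of $u$ in $L/\langle\sigma\rangle$. So $B_1$ is a complete join over $J(u^\perp/u,\phi)$. By (2) it is $(c-1)$-connected, and it is $c$-connected if $q(u)=1$.

Group the simplices with $k(\sigma)=k\ne1$ into *blocks* according to the support $\sigma_0$ of $u$ mod $k$. Adding blocks in order of increasing $k$, with $k=0$ last, attaches complexes $\sigma_0*\Lambda$ along $\partial\sigma_0*\Lambda$. Here $\Lambda$ is as follows.

* If $k\ge2$, then $u=ku'$ in $L_{\sigma_0}$ with $u'$ primitive. We have $\tau\in\Lambda$ exactly when the image of $\tau$ and $u'$ together form an orthogonal partial basis of $L_{\sigma_0}$. So $\Lambda$ is a complete join over $I(u'^\perp/u')$. By (2) it is $(c-1-|\sigma_0|)$-connected, and it is $(c-|\sigma_0|)$-connected if $q(u')=1$.
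* If $k=0$, then $u\in\langle\sigma_0\rangle$. So $\Lambda$ is the whole link of $\sigma_0$ in $J$, which is $(c-|\sigma_0|)$-connected.

Coning now shows that $B_h$ is $(c-1)$-connected.

If $q(u)=1$, then every $u'$ has $q(u')=1$. Hence $B$ is $c$-connected, and so negligible.

Suppose $q(u)=0$. Let $U_\sigma$ be the saturation of $\langle\sigma,u\rangle$. Let $B'$ be the subcomplex of those $\sigma$ with $k(\sigma)\ne0$ and $q|_{U_\sigma}=0$. It consists of $B_1$ and the blocks with $k\geq 2$ and $q(u')=0$. So $(B,B')$ is $c$-connected, and it suffices to contract $B'$ in $J$.

Choose $b$ with $\phi(b)=\psi(b)=1$. Adding $u$ if necessary, we arrange $q(b)=0$. For $\sigma\in B'$ we have $U_\sigma=\mathbb Zu\oplus(U_\sigma\cap b^\perp)$, of rank $\dim\sigma+2$. By the linear case, the subcomplexes
$$J(U_\sigma\cap b^\perp,\phi)\ \subset\ J(U_\sigma,\phi)$$
of $J$ are $(\dim\sigma-1)$-connected and $(\dim\sigma)$-connected respectively. Both are monotone in $\sigma$. By induction over skeleta, there is a map $B'\to J$ carrying each $\sigma$ into the first, and a homotopy from it to the inclusion carried by the second. The map lands in $\mathrm{Lk}(b)$, so it is null-homotopic. This proves the claim.

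**Step 3: slabs.** Fix $\psi$ as in Step 2. Let $J[s,t]$ be the full subcomplex of $J$ on the vertices with $s\le\psi\le t$. We show that it is negligible, by induction on $h=t-s$. This finishes the proof, because every sphere lies in a slab.

Apply Step 2 to $\psi_t=t\phi-\psi$, so that $B=J[t,t]$. This settles $h=0$. Let $h\ge1$ and $\sigma\in B$. The link of $\sigma$ in $J[s,t-1]$ consists of vectors of $\sigma^\perp$ with $1\le\psi_t\le h$, so it is empty unless $\sigma\in B_h$. If $\sigma\in B_h$ and $k=k(\sigma)$, this link is a complete join over
$$I_{\{1,\dots,\lfloor h/k\rfloor\}}(L_\sigma,\psi_t/k),$$
since every element of $L_\sigma$ has a lift with $\phi=1$. It is therefore $(c-|\sigma|)$-connected.

Thus $J[s,t]=X\cup_{B_h}B$, where $(X,J[s,t-1])$ is $c$-connected by coning. Both $X$ and $B$ are negligible. Since $B_h$ is $(c-1)$-connected, the map $X\vee B\to X\cup_{B_h}B$ is $c$-connected. Hence $J[s,t]$ is negligible. ∎

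## 4. The resolution by discs

We smooth corners, and require diffeomorphisms and discs to be standard to infinite order along the boundary. As usual, these conventions do not affect homotopy types.

### Cuts

**(W)** ([Wa], with the handle decompositions of [Sm].) Let $V$ be a compact, stably parallelisable, $(n-1)$-connected $2n$-manifold with $(n-2)$-connected boundary. Every class $x\in H_n(V)$ is represented by an embedded sphere, whose normal bundle depends only on $x$. Put $q(x)=0$ if this bundle is trivial, and $q(x)=1$ otherwise. Then $q=0$ if $n=3,7$, and otherwise $q$ is a quadratic refinement of the intersection form $\lambda$. The triple $(H_n(V),\lambda,q)$ determines $V$ up to diffeomorphism.

Call $V$ **standard of genus $g$** if it is diffeomorphic to $W_{g,1}\natural(S^n\times D^n)^{\natural r}$ for some $r\geq0$. Put $L=H_n(V)$. A neatly embedded $n$-disc $D\subset V$ gives an intersection functional $\ell_D:L\to\mathbb Z$. We say that $D$ has

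* *type $\alpha$* if $\ell_D$ is onto and equals $\lambda(y,-)$ for some $y$ with $q(y)=0$;
* *type $\beta$* if $\ell_D(e)=1$ for some $e$ in the radical of $\lambda$.

In either case, the complement $V_D$ of a tubular neighbourhood of $D$ satisfies the hypotheses of (W), by general position and the exact sequence of $(V,V_D)$. Moreover $H_n(V_D)=\ker\ell_D$. So $V_D$ is standard, of genus $g-1$ for type $\alpha$ and of genus $g$ for type $\beta$. We call $\mathcal M(V_D)\to\mathcal M(V)$ a **cut of size $m$**, where $m-1$ is the genus of $V_D$. We record two consequences.

**(C1)** Take the boundary sum of $D^{2n}\subset S^n\times D^n\subset W_{1,1}$ with $W_{g-1,1}$. This factors $R_g$ as a $\beta$-cut $\beta_g$ followed by an $\alpha$-cut $\alpha_g$, both of size $g$.

**(C2)** If $V$ is standard of genus $g$, any embedding $W_{g,1}\subset \operatorname{int}V$ induces a composite of $\beta$-cuts of size $g+1$. Indeed, an arc to the boundary gives a splitting $V=N\natural W_{g,1}$, and $N\cong(S^n\times D^n)^{\natural r}$ by (W).

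### Systems of discs

Let $V$ be standard, and let $\iota:S^{n-1}\times D^n\to\partial V$ be an embedding. A **framed disc** at *position* $x\in\operatorname{int}D^n$ is a neat embedding $D^n\to V$ with boundary $\iota(-,x)$, together with a normal framing extending the one given by $\iota$. We say that $V$ is **marked of size $m$** if some framed disc $D_0$ defines a cut of size $m$. Every cut arises from a marking.

A **$p$-system** is a $p$-tuple of disjoint framed discs $D_i$ such that $(\ell_{D_i}):L\to\mathbb Z^p$ is onto.

Attach a handle along $\iota$ to obtain $V^+$. A framed disc $D$ closes up to a framed sphere, with class $a_D\in H_n(V^+)=L\oplus\mathbb Za_{D_0}$. In particular $V^+$ is stably parallelisable. We have $\ell_D=\lambda(a_D,-)|_L$, and discs $D,D'$ at different positions have intersection number $\lambda(a_D,a_{D'})$.

At any position, the classes $a_D$ are exactly the $a\in a_{D_0}+L$ with $q(a)=0$. Indeed, the Hurewicz theorem and the Whitney trick represent $a$ by an embedded disc. The obstruction to extending the framing is the normal bundle of the closed-up sphere.

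Let $\bar L$ be $H_n(V^+)$ modulo its radical. We define a complex $A$ according to the type of $D_0$.

* *Type $\alpha$.* The class $a_{D_0}-y$ is in the radical and has $q=0$. So $\bar L=L/\mathrm{rad}\,L$, and $a_{D_0}+L$ maps onto $\bar L$. Put $A=I(\bar L)$.
* *Type $\beta$.* The group $H_n(V^+)$ is the orthogonal sum of the hyperbolic plane $\langle a_{D_0},e\rangle$ and $\ker\ell_{D_0}$. With $\phi=\lambda(-,e)$, the images of $L$ and $a_{D_0}+L$ in $\bar L$ are $\phi^{-1}(0)$ and $\phi^{-1}(1)$. Put $A=J(\bar L,\phi)$.

In both cases $\bar L$ is a sum of $m$ hyperbolic planes, and $A$ has a simplex with $m$ vertices. By Proposition 3, $A$ is $c$-good for $c=m-2-\varepsilon$.

Disjoint framed discs form a system exactly when their classes are the distinct vertices of a simplex of $A$. For type $\beta$, this uses that a simplex of $J$ remains a partial basis when $e$ is adjoined. That holds because pairing with one of its vertices kills the simplex and sends $e$ to $1$.

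Cutting successively along the discs of a $p$-system $\sigma$ gives cuts of sizes $m,m-1,\dots,m-p+1$. Indeed, $D_1$ has the type of $D_0$, and each later $D_j$ has type $\alpha$ with $y=a_{D_j}-a_{D_1}$. Call the resulting manifold $V_\sigma$. It has genus $m-p$.

Let $X_p$ be the space of $p$-systems, and let $G=\mathrm{Diff}_\partial(V)$. Taking positions maps $X_p$ to the ordered configuration space $C_p$ of $\operatorname{int}D^n$, which is simply connected. Let $C_p^<\subset C_p$ be the convex open set where the first coordinates increase, and let $X_p^<$ be its preimage. Form the homotopy quotients
$$Y_p=X_p/\!\!/G,\qquad F_p=X_p^</\!\!/G,\qquad F_0=\mathcal M(V).$$

By isotopy extension, $Y_p\to C_p$ is a fibration with fibre equivalent to $F_p$. In particular $\pi_0F_p=\pi_0Y_p$. By isotopy extension and uniqueness of tubular neighbourhoods, the component of $\sigma$ in $F_p$ is equivalent to $\mathcal M(V_\sigma)$.

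Forgetting discs makes $(F_p)_{p\ge1}$ a semi-simplicial space augmented over $F_0$, with $F_p$ in simplicial degree $p-1$. Write $|F|$ for its realisation.

**Lemma 4.** *The symmetric group $\Sigma_p$ acts trivially on $\pi_0Y_p$. Consequently all faces of a point of $F_p$ lie in one component of $F_{p-1}$.*

*Proof.* Let $\sigma=(D_i)$ be a system, with classes $a_i\in\bar L$. There are pairwise orthogonal $t_i\in L$ with $q(t_i)=0$ and $\ell_{D_j}(t_i)=\delta_{ij}$. For type $\alpha$, complete the $a_i$ to orthogonal hyperbolic pairs. For type $\beta$, do this for the $a_i-a_1$ with $i\ge2$, inside $\langle a_1,e\rangle^\perp$, and put $t_1=e-\sum_{i\ge2}t_i$.

By the Whitney trick, the $t_i$ are represented by disjoint spheres $T_i$ with trivial normal bundles, such that $T_i$ meets $D_i$ transversally once and misses the other discs. Let $U$ be a regular neighbourhood of $\operatorname{im}\iota\cup\bigcup(D_i\cup T_i)$. It consists of a collar on $\operatorname{im}\iota$, together with $p$ handles and a copy of $S^n\times D^n$ plumbed to each handle.

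There is a model for $U$ that depends only on the positions $x=(x_i)$. Take small disjoint balls $b_i$ about the points $(x_i,1)$ of $P=D^n\times[0,2]$, and put
$$U(x)=\Big(S^{n-1}\times\big(P\setminus\textstyle\bigcup_i\operatorname{int}b_i\big)\Big)\ \cup\ \bigcup_i\big(D^n\times\partial b_i\big).$$
The marking is $S^{n-1}\times D^n\times0$, and $T_i=0\times\partial b_i$. The disc $D_i$ is $S^{n-1}$ times the vertical segment from $(x_i,0)$ to $\partial b_i$, capped by $D^n$ times the endpoint. It is framed by the horizontal directions of $P$.

The boundary $S^{n-1}\times\partial P$ is independent of $x$, and $U(x)$ is independent of the ordering of $x$. Move $x$ along a path to any permutation of itself. The manifolds $(V\setminus U)\cup U(x)$ form a bundle over the interval, with trivialised boundary and a system in each fibre. It runs from $(V,\sigma)$ to $V$ with the permuted system. Trivialising the bundle gives the required path in $Y_p$. ∎

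We use the following general facts.

**(D)** ([GRW, Propositions 2.6–2.8].) Let $T_\bullet$ be a semi-simplicial set, $Z$ a Hausdorff space, and $O_\bullet\subset T_\bullet\times Z$ a degreewise open semi-simplicial subspace. If the fibres of $|O_\bullet|\to Z$ are $k$-connected, then this map is $(k+1)$-connected. Also, a semi-simplicial map that is $(k-j)$-connected in each degree $j$ has $k$-connected realisation.

**Proposition 5.** *Let $V$ be marked of size $m$. Then $|F|\to F_0$ is $(m-1-\varepsilon)$-connected. The space $F_p$ is nonempty for $p\le m$, and connected for $p\le m-1-\varepsilon$.*

*Proof.* By transversality, choose a countable dense set $\mathcal S\subset X_1$ of pairwise transverse discs whose positions have distinct first coordinates. For $\sigma\in X_p^<$ with $p\ge0$, let $E(\sigma)$ be the complex of finite sets $\tau\subset\mathcal S$, ordered by first coordinate, such that the concatenation $\sigma\tau$ lies in $X^<_{p+|\tau|}$.

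This complex maps to the link of the image of $\sigma$ in $A$. Lemma 2 applies, with "compatible" meaning disjoint. To check its condition (2), represent the given vertex by a framed disc at a new position to the right of $\sigma$. This disc has intersection number zero with the discs of $\sigma$ and with those of the given finite set. Those discs meet one another in only finitely many points, and $n+2<2n$. So each Whitney disc can be chosen to miss the discs not involved, and the Whitney trick removes all intersections. Finally, approximate the new disc by a member of $\mathcal S$.

Thus $E(\sigma)$ is $(c-p)$-good. The same construction lifts a simplex with $m$ vertices, so $F_p\ne\emptyset$ for $p\le m$.

The pairs $(\sigma,\tau)$ with $\tau\in E(\sigma)$, both nonempty, form a bi-semi-simplicial space. By (D), the projection from its realisation to $|X^<|$ is $c$-connected. Straight lines in the simplices $\sigma\tau$ give a homotopy from this projection to a map that factors through the $c$-connected complex $E(\emptyset)$. Hence $|X^<|$ is $c$-connected. It is the homotopy fibre of $|F|\to F_0$, which proves the first claim.

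Let $1\le p\le c+1$. In a $c$-good complex, any two simplices with $p$ vertices are joined by a chain in which consecutive terms are faces of a common simplex with $p+1$ vertices. This follows by induction on $p$, using links of vertices. Apply it to $E(\emptyset)$, whose simplices meet every component of $X_p^<$. Lemma 4 then shows that $F_p$ is connected. ∎

Finally, let $\sigma\in X_p^<$ with $p\ge1$. Choose $W_{m-p,1}\subset \operatorname{int}V_\sigma$, and join it to $\partial V$ by an arc that avoids $\sigma$ and the marking. This gives $V=N\natural W_{m-p,1}$, where $N$ contains $\sigma$ and is marked of size $p$. For any splitting $V=N\natural W_{h,1}$ with $N$ marked, gluing gives maps
$$Y_k(N)\times M_h\to Y_k(V),\qquad F_k(N)\times M_h\to F_k(V),\tag{3}$$
compatible with positions and faces and, for $Y_k$, with permutations. Restricting to the point $\sigma\in F_p(N)$ gives
$$j_\sigma:M_{m-p}\to F_p .$$
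By (C2), as a map to the component of $\sigma$, this is a composite of cuts of size $m-p+1$.

## 5. Proof of Theorem 1(a)

Use $\mathbb Z[\frac12]$-coefficients. By (C1) it suffices to prove:

*Every cut of size $m\ge d+1+\varepsilon$ is $d$-acyclic.*

We induct on $d$, the case $d=0$ being trivial. Let $d\ge1$, and choose a marking that gives the cut. By Proposition 5, $F_1$ is connected, so we must show that $H_d(F_0,F_1)=0$.

For $p\ge1$, let $Q_p$ and $Q_p^<$ be the mapping cones, on singular chains, of
$$Y_p\to F_0\times C_p\qquad\text{and}\qquad F_p\to F_0\times C_p^< .$$
The group $\Sigma_p$ acts freely on $C_p$, so $Q_p$ is a complex of free $\Sigma_p$-modules. Put $\bar Q_p=Q_p\otimes_{\Sigma_p}\mathrm{sgn}$. The alternating sum of the faces descends to the $\bar Q_p$, just as it does for oriented simplicial chains. Placing the $p$-th term in column $p-1$, we obtain maps
$$Q_1=Q_1^<\longrightarrow \operatorname{Tot}Q^<\longrightarrow\operatorname{Tot}\bar Q.\tag{4}$$

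The spaces $C_p^<$ are contractible. Hence $H_d(Q_1)=H_d(F_0,F_1)$, and $H_d(\operatorname{Tot}Q^<)=H_d(F_0,|F|)$. The latter vanishes by Proposition 5. It therefore suffices to show that the composite (4) is injective on $H_d$. As $Q_1=\bar Q_1$, this follows from
$$H_i(\bar Q_p)=0\quad\text{for } p\ge2 \text{ and } i\le r:=d+2-p.\tag{5}$$

To prove (5), we may assume $r\ge0$. Since $r-1<d$, the induction hypothesis says that every cut of size at least $m-p+1$ is $(r-1)$-acyclic. This has two consequences.

First, $H_i(F_0,F_p)=0$ for $i<r$. For $r=1$ this holds because $F_p$ is nonempty. For $r\ge2$, the space $F_p$ is connected, and $F_p\to F_0$ is a composite of such cuts. The relative Serre spectral sequence over the simply connected space $C_p$ now gives
$$H_i(Q_p)=0\ \ (i<r),\qquad H_r(Q_p)\cong H_r(F_0,F_p).$$
On the right, $\Sigma_p$ acts by the monodromy over $C_p/\Sigma_p$.

Second, $H_{r-1}(F_p)$ is generated by the images of the maps $j_\sigma$. By (3), the map
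$$H_0(F_p(N))\otimes H_{r-1}(M_{m-p})\to H_{r-1}(F_p)$$
is equivariant for the monodromy. By Lemma 4 applied to $N$, the action on its source is trivial. So $\Sigma_p$ acts trivially on $H_{r-1}(F_p)$.

The equivariant exact sequence
$$H_r(F_0)\to H_r(F_0,F_p)\to H_{r-1}(F_p)$$
thus exhibits $H_r(Q_p)$ as an extension of trivial $\Sigma_p$-modules. Since $p\ge2$ and $2$ is invertible, $H_r(Q_p)\otimes_{\Sigma_p}\mathrm{sgn}=0$. As $Q_p$ is free over $\Sigma_p$ and has no homology below degree $r$, this proves (5). ∎

## 6. Proof of Theorem 1(b) and (c)

Use integer coefficients. Let $V$ be marked of size $m$, and let $1\le d\le m-2-\varepsilon$.

Split $V=N_1\natural W_{m-1,1}$ as in §4. Put $N_p=N_1\natural W_{p-1,1}$, so that $V=N_p\natural W_{m-p,1}$. Choose nested systems $\sigma_p=(D_1,\dots,D_p)\in X_p^<(N_p)$. For $p\ge2$ one can take $D_p$ in the class $a_{D_1}+z$, where $z$ is a standard basis vector of the last summand of $N_p$.

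Write $j_p=j_{\sigma_p}$. By Lemma 4, every face map $d_i$ satisfies
$$d_i\,j_{p+1}\simeq j_p\,s,\tag{6}$$
through a homotopy that lifts to $F_p(N_{p+1})\times M_{m-p-1}$.

By Proposition 5, $H_d(|F|,F_1)\to H_d(F_0,F_1)$ is onto. Consider the skeletal spectral sequence
$$E^1_{p,i}=H_i(F_p)\ \Longrightarrow\ H_{p-1+i}(|F|,F_1),\qquad p\ge2 .$$
In both inductions below, the following will hold.

**(H)** For $2\le p\le d+1$, all cuts of size $m-p+1$ are $(d-p+1)$-acyclic.

For these $p$ the space $F_p$ is connected, so (H) implies that $j_p$ is $(d-p+1)$-acyclic.

**Lemma 6.** *Assume (H). Let $p$ be even with $2\le p\le d+1$, and suppose that $H_{d-p+1}(R_{m-p})=0$. Then $E^2_{p,d-p+1}=E^2_{p+1,d-p}=0$.*

*Proof.* There is an odd number of faces $F_{p+1}\to F_p$, so (6) gives $d^1j_{p+1}=j_ps$ on homology. In degree $d-p+1$, both $j_p$ and $s$ are onto, so $d^1$ is onto. In degree $d-p$, both are injective and $j_{p+1}$ is onto, so $d^1$ is injective. ∎

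### Proof of (b)

We show by induction on $m$ that cuts of size $m$ are $d$-acyclic when $2d\le m-2$. We may assume $d\ge1$, so that $d\le m-3$. For $p\ge2$,
$$2(d-p+1)\le m-2p\le (m-p)-2 .$$
By induction and (C1), this gives (H) and the hypothesis of Lemma 6 for every even $p$. So $E^2$ vanishes in total degree $d$, and $H_d(F_0,F_1)=0$. Now apply (C1). ∎

### Two facts for $n=3,7$

Let $\Gamma_g=\pi_0\mathrm{Diff}_\partial(W_{g,1})$.

**(K)** ([Kre]; see also [Kr2, §1].) For $n=3,7$, the map $\Gamma_g\to \mathrm{Sp}_{2g}(\mathbb Z)$ is onto. Its kernel, modulo the image of $\Gamma_0$, is $\mathrm{Hom}(H_n(W_{g,1}),\Pi)$, where $\Pi=\operatorname{im}(\pi_nSO(n)\to\pi_nSO(n+1))$. This identification is equivariant and compatible with stabilisation.

**Lemma 7.** *Let $n=3,7$. Then $H_1(R_2)=0$. For $m\geq 2$, the map $R_{m-1}\to R_m$ that adds a summand $W_{1,1}$ to both manifolds is zero on homology.*

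*Proof.* The group $\mathrm{Sp}_4(\mathbb Z)$ is generated by transvections, which are conjugate into $\mathrm{Sp}_2(\mathbb Z)$. The module $\mathrm{Hom}(\mathbb Z^4,\Pi)$ is generated by the translates of $\mathrm{Hom}(\mathbb Z^2,\Pi)$. By (K), $\Gamma_1$ normally generates $\Gamma_2$. So $H_1(R_2)=0$.

Write $W_{m,1}=W_{2,1}\natural W$ with $W=W_{m-2,1}$. Let $W',W''\subset W_{2,1}$ be the two copies of $W_{1,1}$, each arranged to meet the boundary in just the gluing disc. Let $G$, $G'$, $G''$ and $G_0$ be the groups of diffeomorphisms supported in $W_{m,1}$, $W'\natural W$, $W''\natural W$ and $W$. The map in question is equivalent to the inclusion $(BG',BG_0)\to(BG,BG'')$.

Choose $t\in\mathrm{Diff}_\partial(W_{2,1})$ interchanging the two summands, with $t(W')=W''$. It centralises $G_0$ and conjugates $G'$ to $G''$. Let $x$ be a relative cycle of $(BG',BG_0)$. The standard homotopy from the identity of $BG$ to conjugation by $t$ shows that $x$ is homologous to $txt^{-1}\pm[t]\times[\partial x]$, where $[t]\in H_1(M_2)$.

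The chain $txt^{-1}$ lies in $BG''$. Since $H_1(R_2)=0$, the class $[t]$ comes from $H_1(\mathcal M(W''))$. So $[t]\times[\partial x]$ also comes from $BG''$. ∎

### Proof of (c)

We prove two statements together, by induction on $m$:

* cuts of size $m$ are $d$-acyclic if $3d\le2m-2$;
* $R_m$ is $d$-acyclic if $3d\le 2m-1$.

Lemma 7 settles $m\le2$. Let $m\ge3$, $d\geq1$ and $3d\le2m-1$. Then $d\le m-2$, and
$$3(d-p+1)\le 2m+2-3p .$$
By induction, this gives (H), and the hypothesis of Lemma 6 for $p\ge4$. If $3d\le2m-2$, that hypothesis holds for $p=2$ as well. Both statements then follow as in (b).

It remains to show that $H_d(R_m)=0$ when $3d=2m-1$. In this case $m\ge5$.

**Step 1: every class comes from a product.** Let $P_k$ be any one of the three families of pairs $\beta_k\to R_k\to\alpha_k$ of (C1). Form the homotopy pushout of pairs
$$Z(P)=(P_3\times M_{m-3})\ \cup_{P_2\times M_{m-3}}\ (P_2\times M_{m-2}).$$
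Gluing gives a map $Z(P)\to P_m$, natural in the family. We claim that it is onto on $H_d$ for $P=\alpha$ and $P=\beta$.

Take the marked manifold $V$ that gives the cut $P_m$. Then $P_k\simeq(F_0(N_k),F_1(N_k))$ for $k\ge2$, by Proposition 5. The homotopy pushouts
$$Z_p=(F_p(N_3)\times M_{m-3})\ \cup_{F_p(N_2)\times M_{m-3}}\ (F_p(N_2)\times M_{m-2})$$
form an augmented semi-simplicial space that maps to $F$, and $(Z_0,Z_1)\simeq Z(P)$. The maps $j_2,j_3$ lift to maps $\tilde j_2,\tilde j_3$ into $Z_2,Z_3$, and these still satisfy (6).

By Lemma 6, the columns $p\ge4$ contribute nothing in total degree $d$. So, writing $|F|_3$ for the part of $|F|$ built from $F_1,F_2,F_3$, the group $H_d(|F|_3,F_1)$ maps onto $H_d(F_0,F_1)$. There is an exact sequence
$$H_{d-1}(F_2)\to H_d(|F|_3,F_1)\to H_{d-2}(F_3)\xrightarrow{d^1}H_{d-2}(F_2),$$
and a compatible one for $Z$.

Let $z\in H_d(|F|_3,F_1)$. By (H), its image in $H_{d-2}(F_3)$ has the form $j_3y$. Then $j_2sy=d^1j_3y=0$, and so $sy=0$, again by (H). Hence $d^1\tilde j_3y=0$, and $\tilde j_3y$ lifts to a class $\tilde z\in H_d(|Z|_3,Z_1)$. The difference between $z$ and the image of $\tilde z$ comes from $H_{d-1}(F_2)$. That group is the image of $j_2$, so it comes from $H_{d-1}(Z_2)$. Thus $z$ lifts to $H_d(|Z|_3,Z_1)$, which proves the claim.

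**Step 2: the products vanish.** We claim that $Z(P)\to P_m$ is zero on $H_d$ for $P=R$ and $P=\alpha$.

The pairs $R_2$ and $R_3$ are $1$-acyclic, and hence so are $\alpha_2$ and $\alpha_3$. Since $3(d-2)=2(m-3)-1$, the pairs $R_{m-2}$ and $R_{m-3}$ are $(d-2)$-acyclic. The two maps
$$P_3\times M_{m-4}\to P_3\times M_{m-3}\to Z(P)$$
have the relative homology of the products of pairs $P_3\times R_{m-3}$ and $P_2\times R_{m-2}$. By the Künneth theorem, both maps are $d$-acyclic. So $H_d(Z(P))$ comes from $P_3\times M_{m-4}$, and its image in $H_d(P_m)$ lies in the image of $H_d(P_{m-1})$.

For $P=R$ this image is zero, by Lemma 7. For $P=\alpha$, note that $H_{d-1}(\beta_{m-1})=0$, because $3(d-1)=2(m-1)-2$. So $H_d(R_{m-1})\to H_d(\alpha_{m-1})$ is onto, and Lemma 7 applies again.

**Conclusion.** Steps 1 and 2 give $H_d(\alpha_m)=0$. They also show that $H_d(\beta_m)\to H_d(R_m)$ is zero, because its composite with the surjection from $H_d(Z(\beta))$ factors through $H_d(Z(R))$. The exact sequence
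$$H_d(\beta_m)\to H_d(R_m)\to H_d(\alpha_m)$$
now gives $H_d(R_m)=0$. ∎
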